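\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rmk}[definition]{Remark}
\newtheorem{quest}[definition]{Question}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lem}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Uniform density of values of generic quadratic forms]{Uniform density of values of generic quadratic forms and gaps in the spectra of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11H55, 11J25, 11K60, 11P21}

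\begin{abstract}
We study how closely the values of a generic indefinite quadratic form in $n\ge3$ variables, taken at integer vectors of norm at most $T$, approach all points of an interval at once. The mean spacing of these values is of order $T^{-(n-2)}$, while the best known bound for the largest gap has been $T^{-(n-2)/2+\eps}$. Kelmer and Yu asked whether the loss of half of the exponent is necessary. We show that it is not necessary in any dimension, and that the true exponent differs from $n-2$ by at most $\min\{1,200/n\}$. We also prove that, for $n\ge200$, the gaps at height $E$ in the spectrum of almost every flat $n$-torus are $O(E^{1-n/2+100/n})$, the mean spacing being of order $E^{1-n/2}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Approximating all targets at once}

Let $n\ge3$ and let $Q$ be a non-degenerate indefinite quadratic form on $\R^n$. For $\xi\in\R$, $\kappa>0$ and $T>1$ consider the system
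\begin{equation}\label{eq:system}
|Q(v)-\xi|<T^{-\kappa},\qquad \|v\|\le T,\qquad v\in\Z^n.
\end{equation}
By Margulis' solution of the Oppenheim conjecture \cite{Mar}, the set $Q(\Z^n)$ is dense in $\R$ unless $Q$ is proportional to a rational form. The system \eqref{eq:system} measures how quickly it becomes dense.

Throughout, ``almost every'' refers to Lebesgue measure on the coefficients of $Q$. For almost every $Q$, the number of $v\in\Z^n$ with $\|v\|\le T$ and with $Q(v)$ in a given interval is of order $T^{n-2}$ \cite{EMM}. Thus the natural threshold in \eqref{eq:system} is $\kappa=n-2$. It is the correct one when the target is prescribed: given $\xi$ and $\kappa<n-2$, for almost every $Q$ the system is solvable for all large $T$. This is due to Ghosh, Gorodnik and Nevo \cite{GGN} for $n=3$, to Athreya and Margulis \cite{AM} for $\xi=0$, and to Kelmer and Yu \cite{KY} in general. In these results, however, the exceptional set of forms depends on $\xi$, so they do not bound the largest gap between the values of a single form. That gap is described by the following quantity.

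\begin{definition}
The \textsl{uniform density exponent} $\hat\kappa(Q)$ is the supremum of those $\kappa$ with the following property: for each compact $I\subset\R$ there is $T_0$ such that \eqref{eq:system} is solvable for all $T\ge T_0$ and all $\xi\in I$.
\end{definition}

\begin{rmk}\label{rem:known}
Let us summarize what is known about this exponent.
\begin{itemize}
\item[(i)] By the count above and the pigeonhole principle, $\hat\kappa(Q)\le n-2$ for almost every $Q$. The exponent does not change when $Q$ is rescaled, so one may equally well use the Haar measure class on forms of fixed determinant, as is done in \cite{GK,KY}.
\item[(ii)] Bourgain \cite{Bou} studied the problem for generic diagonal ternary forms. He obtained the exponent $2/11$, and $1/2$ under the Lindel\"of hypothesis. Ghosh and Kelmer \cite{GK} proved that $\hat\kappa(Q)\ge1/2$ for almost every ternary form. Using the second moment formula of Rogers \cite{Rog}, Kelmer and Yu \cite{KY} proved that for every $n\ge3$ and almost every $Q$
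\begin{equation}\label{eq:half}
\hat\kappa(Q)\ge\frac{n-2}2 .
\end{equation}
To our knowledge this is the best bound in the literature.
\item[(iii)] The factor $1/2$ arises as follows. A variance estimate shows that a window of length $T^{-\kappa}$ is missed with probability $O(T^{\kappa-(n-2)})$, and there are about $T^\kappa$ windows.
\end{itemize}
\end{rmk}

In the remark following Theorem 2 of \cite{KY}, Kelmer and Yu raise a question which for quadratic forms reads as follows.

\begin{quest}\label{q:KY}
Is \eqref{eq:half} best possible, or is the loss of half of the exponent caused by the method?
\end{quest}

Our first theorem answers Question \ref{q:KY} in every dimension, and determines the exponent up to an error which tends to zero as $n$ grows. Put
\[
\kappa_n:=\max\Big\{\frac{2(n-2)}3,\ \ n-3,\ \ n-2-\frac{200}n\Big\}.
\]

\begin{theorem}\label{thm:indef}
For every $n\ge3$ and almost every indefinite quadratic form $Q$ on $\R^n$,
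\[
\kappa_n\le\hat\kappa(Q)\le n-2 .
\]
More precisely, let $0<\kappa<\kappa_n$, let $\eps>0$ and let $I$ be compact. Then for all large $T$ and all $\xi\in I$ the system \eqref{eq:system} has at least $T^{n-2-\kappa-\eps}$ solutions. If $n\ge200$, the set $I$ may be replaced by $[-T^\eta,T^\eta]$ for any fixed $\eta<2$.
\end{theorem}

In particular, for ternary forms the exponent $1/2$ improves to $2/3$.

\subsection{Gaps in the definite case}

Now let $Q$ be positive definite and let $E_1<E_2<\cdots$ be the elements of $Q(\Z^n)$. Up to the factor $4\pi^2$ these are the distinct Laplace eigenvalues of a flat $n$-torus, and every flat torus arises in this way. There are $O(E^{n/2})$ of them below $E$, so $E_{j+1}-E_j\gg E_j^{1-n/2}$ for infinitely many $j$.

Davenport and Lewis conjectured that $E_{j+1}-E_j\to0$ for every irrational form in $n\ge5$ variables. This was proved by Bentkus and G\"otze \cite{BG} for $n\ge9$ and by G\"otze \cite{Got} for $n\ge5$. For almost every form, Schmidt's counting theorem \cite{Sch} gives the rate $E_{j+1}-E_j\ll E_j^{1-n/4+\eps}$, with the same square-root loss as in Remark \ref{rem:known}(iii). We remove almost all of this loss.

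\begin{theorem}\label{thm:def}
For almost every positive definite quadratic form on $\R^n$, every $\eps>0$ and all large $j$,
\[
E_{j+1}-E_j\le
\begin{cases}
E_j^{\frac{3-n}2+\frac3{2n-6}+\eps}&\text{if }n\ge6,\\[1mm]
E_j^{1-\frac n2+\frac{100}n}&\text{if }n\ge200.
\end{cases}
\]
\end{theorem}

\begin{rmk}
The results have two limitations.
\begin{itemize}
\item[(i)] We expect that $\hat\kappa(Q)=n-2$ almost everywhere, and that the right exponent in Theorem \ref{thm:def} is $1-n/2+\eps$. We do not prove this for any $n$. The constant $200$ has not been optimized.
\item[(ii)] In the range $\kappa<(n-2)/2$, the paper \cite{KY} gives an asymptotic formula for the number of solutions, and it also treats certain forms of higher degree. In our larger range we obtain only a lower bound, and we consider only quadratic forms.
\end{itemize}
\end{rmk}

\subsection{Outline of the paper}

In Section \ref{sec:main} we deduce both theorems from a bound for the measure of the set of forms which miss a given window. If a window is missed, then it is missed by the lattice points in each of $k$ prescribed regions. We place these regions in general position and estimate the mean of a product of $k$ squared error terms, one for each region. The use of products over transverse regions is borrowed from multilinear restriction theory \cite{BCT}.

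In Section \ref{sec:moment} this mean is reduced to a count of approximate linear relations among the matrices $vv^t$. Reductions of this type, by averaging over the coefficients of the form, go back to the work of Sarnak \cite{Sar} and VanderKam \cite{Van} on eigenvalue correlations. The count is carried out in Section \ref{sec:few} for $k<n$, and in Section \ref{sec:many} for $k$ of order $n^2$.

\section{A Measure Estimate and Proofs of Theorems \ref{thm:indef} and \ref{thm:def}}\label{sec:main}

\subsection{The main estimate}

Call a pair $(k,\alpha)\in\N\times(0,\infty)$ \textsl{admissible} if one of the following holds:
\begin{itemize}
\item[(a)] $k=2$ and $\alpha\le\min\{1,(n-2)/2\}$;
\item[(b)] $k\ge2$ and $\alpha\le n-k-2$;
\item[(c)] $n\ge200$, $k=\lfloor n^2/200\rfloor$ and $\alpha\le1$.
\end{itemize}
The next theorem says that a window in which about $T^\alpha$ values are expected is missed with probability at most about $T^{-k\alpha}$. The variance bound corresponds to $k=1$.

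\begin{theorem}\label{thm:hole}
Let $(k,\alpha)$ be admissible, let $Q_0$ be a non-degenerate form on $\R^n$, let $a\in Q_0(\R^n\setminus\{0\})$ and let $\eps>0$. Then there are a neighborhood $U$ of $Q_0$ and constants $c,R>0$ such that the function
\[
N_Q(\xi,T):=\#\big\{v\in\Z^n:\ \|v\|\le RT,\ |Q(v)-\xi|\le T^{2-n+\alpha+\eps}\big\}
\]
satisfies
\[
\Leb\big\{Q\in U: N_Q(\xi,T)<T^{\alpha-\eps}\big\}\le T^{-k\alpha+\eps}
\]
for all large $T$ and all $\xi$ with $|\xi-aT^2|\le cT^2$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:indef} assuming Theorem \ref{thm:hole}}

The upper bound was explained in Remark \ref{rem:known}(i). For the lower bound take
\[
\begin{cases}
k=2,\ \alpha=(n-2)/3&\text{if }n\le4,\\
k=n-3,\ \alpha=1&\text{if }5\le n<200,\\
k=\lfloor n^2/200\rfloor,\ \alpha=n/(k+1)&\text{if }n\ge200.
\end{cases}
\]
In the third case $\alpha<200/n$. Thus the pair is always admissible, and $\kappa_0:=n-2-\alpha\ge\kappa_n$. Moreover $k\alpha=\kappa_0$ in the first two cases and $k\alpha=\kappa_0+2$ in the third.

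Fix $0<\eps<(\kappa_0-\kappa)/2$ and a non-degenerate indefinite $Q_0$, and apply Theorem \ref{thm:hole} with $a=0$. Let $I_T=[-N,N]$ for a fixed $N\in\N$ in the first two cases, and $I_T=[-cT^2,cT^2]$ in the third. The grid $I_T\cap T^{-\kappa_0+2\eps}\Z$ has $O(T^{k\alpha-2\eps})$ points. Hence, outside a subset of $U$ of measure $O(T^{-\eps})$, we have $N_Q(\xi',T)\ge T^{\alpha-\eps}$ at every grid point $\xi'$. By the Borel--Cantelli Lemma, for almost every $Q\in U$ this holds for all large $T$ of the form $2^j$.

Given a large real $T'$, choose $T=2^j$ with $RT\le T'<2RT$. Let $|\xi|\le N-1$ in the first two cases, and $|\xi|\le(T')^\eta$ in the third. The windows of radius $T^{-\kappa_0+\eps}$ around the grid points are disjoint, and $\gg T^{\kappa_0-2\eps-\kappa}$ of them lie within distance less than $(T')^{-\kappa}$ of $\xi$. So \eqref{eq:system}, with $T'$ in place of $T$, has $\gg (T')^{n-2-\kappa-3\eps}$ solutions. It remains to cover the non-degenerate indefinite forms by countably many sets $U$, and to let $N\to\infty$ and $\eps\to0$ along sequences. \qed

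\subsection{Proof of Theorem \ref{thm:def} assuming Theorem \ref{thm:hole}}

Take $k=n-4$ for the first bound and $k=\lfloor n^2/200\rfloor$ for the second, and put $\alpha=n/(k+1)$. These pairs are admissible; for the first, note that $n/(n-3)\le2$ when $n\ge6$. With $\kappa_0=n-2-\alpha$ we have $k\alpha=\kappa_0+2$.

Apply Theorem \ref{thm:hole} to a positive definite $Q_0$, with $a=1$ and a small $\eps$, and let $T^2$ run through the powers of $1+c$. The grid $[T^2,(1+c)T^2]\cap T^{-\kappa_0+2\eps}\Z$ has $O(T^{k\alpha-2\eps})$ points. As before, for almost every $Q\in U$ and all large such $T$, every grid point lies within $T^{-\kappa_0+\eps}$ of a value of $Q$. Therefore $E_{j+1}-E_j\ll E_j^{-\kappa_0/2+\eps}$. Finally, $\kappa_0=n-3-3/(n-3)$ for the first choice of $k$, and $\kappa_0>n-2-200/n$ for the second. \qed

\section{Proof of Theorem \ref{thm:hole}}\label{sec:moment}

We identify quadratic forms with symmetric matrices, and use Euclidean norms on vectors and matrices. For $x,y\in\R^n$ write
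\[
xy:=\tfrac12(xy^t+yx^t),\qquad x^2:=xx^t,
\]
so that $Q(x)=\operatorname{tr}(Qx^2)$. By the \textsl{projection along} a set of vectors we mean the orthogonal projection whose kernel is their span. We put $e(z):=e^{2\pi iz}$ and $h:=\lfloor n/2\rfloor$, and fix an admissible pair $(k,\alpha)$.

\subsection{Balls in general position}

We say that finitely many closed balls in $\R^n$ are in \textsl{general position} if, whenever one point is selected from each ball, the following hold.
\begin{itemize}
\item[(G1)] Any $n$ or fewer of the points are linearly independent.
\item[(G2)] (Required in case (c) only.) If $P$ is the projection along $h$ of the points, and $z$ runs through $k-h$ further points, then the matrices $(Pz)^2$ are linearly independent.
\end{itemize}
By compactness, the corresponding Gram determinants are then bounded away from zero.

\begin{lem}\label{lem:gp}
Let $Q_0$ and $a$ be as in Theorem \ref{thm:hole}. For every $M$ there are $M$ balls in general position whose centers satisfy $Q_0(x)=a$.
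\end{lem}

\begin{proof}
Let $\Sigma$ be a connected component of the analytic hypersurface $\{x\ne0:Q_0(x)=a\}$. Since $n\ge3$, the polynomial $Q_0-a$ is irreducible, so it divides every polynomial vanishing on $\Sigma$. Hence $\Sigma$ spans $\R^n$, and the matrices $x^2$, $x\in\Sigma$, span a subspace of codimension at most one in the symmetric matrices. In case (c) it follows that, for any orthogonal projection $P$ of rank $n-h$, the matrices $(Px)^2=Px^2P$ span a space of dimension at least $\binom{n-h+1}2-1\ge k$.

Thus each single instance of (G1) or (G2) can be satisfied by choosing points of $\Sigma$ one after another. Each instance amounts to the non-vanishing of a polynomial, namely a Gram determinant with denominators cleared. A finite product of non-zero analytic functions on the connected manifold $\Sigma^M$ is non-zero, so some $M$-tuple satisfies all instances. Small balls around these points have the required property.
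\end{proof}

\subsection{A counting problem}

Fix $0<\eps<1$. Let $T$ be large, and put
\[
K:=T^\eps,\qquad \Lambda:=T^{-1}\Z^n .
\]
Constants implied by $\ll$ and $O(\cdot)$ may depend on $n$, $\eps$, the balls and other fixed data, but not on $T$. We write $f\lesssim g$ if $f\ll K^Cg$ with $C$ depending only on $n$.

Let $\Omega_1,\dots,\Omega_k$ be balls in general position. A \textsl{configuration} is a tuple $(\mathbf x,\mathbf y)=(x_i,y_i)_{i\le k}$ with
\[
x_i,y_i\in\Lambda\cap\Omega_i,\qquad\|x_i-y_i\|\le K^{-2}.
\]
For $s>0$ let $\omega_s(\mathbf x,\mathbf y)$ be the Lebesgue measure of the set of $(\lambda,\mu)\in\R^k\times\R^k$ such that
\begin{equation}\label{eq:rel}
\tfrac12\le|\lambda_i|,|\mu_i|\le K\quad(1\le i\le k),\qquad
\Big\|\sum_{i=1}^k\big(\lambda_ix_i^2-\mu_iy_i^2\big)\Big\|\le s .
\end{equation}
Summing over all configurations, set
\[
\mc E_k(s):=s^{-2k}T^{-2nk}\sum_{(\mathbf x,\mathbf y)}\omega_s(\mathbf x,\mathbf y).
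\]

\begin{prop}\label{prop:count}
If $T^{\alpha-n}\le s\ll K/T$, then $\mc E_k(s)\lesssim T^{-k\alpha}$.
\end{prop}

This is proved in Sections \ref{sec:few} and \ref{sec:many}.

\subsection{Completion of the proof of Theorem \ref{thm:hole}}

It suffices to bound the measure in question by $\lesssim T^{-k\alpha}$. Indeed, decreasing $\eps$ enlarges the set being measured, so we can afterwards replace $\eps$ by $\eps/(C+1)$.

Put $m=\lceil n/\eps\rceil$ and take $km$ balls $\Omega_i$ from Lemma \ref{lem:gp}. Choose $R$ so that they lie in $\{\|x\|\le R\}$. Let $w_i\ge0$ be a smooth function supported in $\Omega_i$ and positive at its center. Let $\chi:\R\to[0,1]$ be smooth and even, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Put $\psi(z)=\int\chi(\lambda)e(\lambda z)\dd\lambda$; this is a real Schwartz function of integral $1$. With $\zeta=\xi/T^2$ define
\[
S_i(s):=s^{-1}T^{-n}\sum_{x\in\Lambda}w_i(x)\,\psi\Big(\frac{Q(x)-\zeta}s\Big).
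\]
Let $s_0>s_1>\dots>s_m$ be the geometric progression with $s_0=K/T$ and $s_m=T^{\alpha-n}$. Then $s_{j-1}/s_j\le K$.

\smallskip
\textit{The coarsest scale.} For $Q$ near $Q_0$ the gradient of $Q$ does not vanish on $\Omega_i$. So the push-forward of $w_i(x)\dd x$ under $Q$ has a density $p_i(Q,\cdot)$ which is continuous in both variables, and $p_i(Q_0,a)>0$. Choose a small closed ball $U$ around $Q_0$ and $c>0$ such that $p_i(Q,\zeta)\gg1$ for all $i$, all $Q\in U$ and $|\zeta-a|\le c$.

The derivatives of order $N$ of the summand in $S_i(s_0)$ are $O_N(s_0^{-N})$. By Poisson summation, for every $N>n$,
\[
S_i(s_0)=\int p_i(Q,\zeta+s_0z)\,\psi(z)\dd z+O_N(TK^{-N})=p_i(Q,\zeta)+o(1),
\]
uniformly in $Q$ and $\zeta$. Hence $S_i(s_0)\gg1$.

\smallskip
\textit{The finest scale.} Suppose that $N_Q(\xi,T)<T^{\alpha-\eps}$. Then fewer than $T^\alpha/K$ points $x\in\Lambda\cap\Omega_i$ satisfy $|Q(x)-\zeta|\le Ks_m$. Thus
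\[
|S_i(s_m)|\ll_N K^{-1}+T^nK^{-N}=o(1)
\]
for $N$ large. Consequently, for each $i$ there is $j\le m$ such that
\[
\Delta_{i,j}:=S_i(s_j)-S_i(s_{j-1})
\]
satisfies $|\Delta_{i,j}|\gg1$. As there are $km$ balls, the same $j$ occurs for at least $k$ of them. There are $O(1)$ choices of $j$ and of these $k$ balls. By Markov's Inequality it is enough to prove, after relabeling, that
\begin{equation}\label{eq:moment}
\int_U\prod_{i=1}^k|\Delta_{i,j}|^2\dd Q\lesssim T^{-k\alpha}.
\end{equation}

\smallskip
\textit{The moment.} Put $s=s_{j-1}$ and $\phi(\lambda)=\chi(\lambda s_j/s)-\chi(\lambda)$. Then $|\phi|\le1$, the function $\phi$ is supported in $\{\frac12\le|\lambda|\le K\}$, and
\[
\Delta_{i,j}=s^{-1}T^{-n}\sum_{x\in\Lambda}w_i(x)\int\phi(\lambda)\,e\Big(\frac{\lambda(Q(x)-\zeta)}s\Big)\dd\lambda .
\]
Partition $\Omega_i$ into $\lesssim1$ cells of diameter at most $K^{-2}$. By the Cauchy--Schwarz Inequality, $|\Delta_{i,j}|^2$ is $\lesssim$ the sum of the squared moduli of the contributions of the cells.

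Next, majorize the indicator function of $U$ by a fixed non-negative integrable function $W$ whose Fourier transform is supported in the unit ball. Expand the squares and integrate over $Q$. We obtain a sum over configurations, and an integral over $(\lambda,\mu)$, of bounded factors multiplied by
\[
s^{-2k}T^{-2nk}\int W(Q)\,e\Big(s^{-1}\operatorname{tr}\Big(Q\sum_i(\lambda_ix_i^2-\mu_iy_i^2)\Big)\Big)\dd Q .
\]
The last integral is bounded, and the whole integrand vanishes unless \eqref{eq:rel} holds. Hence the left side of \eqref{eq:moment} is $\lesssim\mc E_k(s)$, and Proposition \ref{prop:count} finishes the proof. \qed

\section{Approximate Relations and Proof of Proposition \ref{prop:count} in Cases (a) and (b)}\label{sec:few}

We use two elementary facts about pairs $x,y\in\Lambda\cap\Omega_i$. If $x$ and $y$ are not parallel, then $\|x\wedge y\|\ge T^{-2}$. Also, summing over primitive directions $u\in\Z^n$ and using $n\ge3$,
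\begin{equation}\label{eq:parallel}
\#\{(x,y):x\parallel y\}\ll\sum_{0<\|u\|\ll T}\frac{T^2}{\|u\|^2}\ll T^n .
\end{equation}

\subsection{A bound for the weights}

In cases (a) and (b) we have $2\le k<n$. Given a configuration, let $X$ and $Y$ be the $n\times k$ matrices with columns $x_i$ and $y_i$. Let $P$ be the projection along $x_1,\dots,x_k$, and write
\[
Y=XA+Z,\qquad Z=PY,\qquad A=X^+Y,\qquad X^+=(X^tX)^{-1}X^t .
\]
By (G1) the matrix $X^+$ is bounded, so $A$ differs from the identity matrix by $O(K^{-2})$.

\begin{lem}\label{lem:forest}
Suppose that $\omega_s(\mathbf x,\mathbf y)>0$. Then $\|Z\|\ll s$. Moreover, if $F$ is a forest on $\{1,\dots,k\}$, with each edge written as an ordered pair in either order, then
\[
\omega_s(\mathbf x,\mathbf y)\lesssim s^k\prod_{(i,j)\in F}\frac s{\max\{s,|A_{ij}|\}} .
\]
\end{lem}

\begin{proof}
Let $D_\lambda$ and $D_\mu$ be the diagonal matrices with entries $\lambda_i$ and $\mu_i$. By \eqref{eq:rel},
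\[
XD_\lambda X^t-YD_\mu Y^t=O(s).
\]
Multiplying on the left by $P$ gives $ZD_\mu Y^t=O(s)$. Since $D_\mu^{-1}$ is bounded and $Y^t$ has a bounded right inverse, $\|Z\|\ll s$.

Multiplying instead by $X^+$ on the left and by its transpose on the right gives $AD_\mu A^t=D_\lambda+O(s)$. Hence
\begin{equation}\label{eq:entries}
A_{ij}\mu_j=\lambda_i(A^{-1})_{ji}+O(s)\qquad\text{for all }i,j .
\end{equation}
Fix one solution $(\lambda^0,\mu^0)$ of \eqref{eq:rel}. For any other solution put $\sigma_i=\lambda_i/\lambda^0_i$ and $\tau_i=\mu_i/\mu_i^0$; these ratios are $\lesssim1$ in absolute value. Comparing \eqref{eq:entries} for the two solutions gives $|A_{ij}||\tau_j-\sigma_i|\lesssim s$. For $i=j$ this says that $|\tau_j-\sigma_j|\lesssim s$. It follows that
\[
|\sigma_i-\sigma_j|\lesssim\frac s{\max\{s,|A_{ij}|\}}\qquad\text{for all }i,j.
\]
Now integrate first over the $\tau_j$, and then over the $\sigma_j$, removing the leaves of $F$ one at a time.
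\end{proof}

As a consequence of the first assertion, whenever $\omega_s(\mathbf x,\mathbf y)>0$ we have
\begin{equation}\label{eq:angle}
\|x_j\wedge y_j\|\ll\max_{i\ne j}\max\{s,|A_{ij}|\}\qquad\text{for all }j.
\end{equation}

\subsection{Proof in case (b)}

Consider a configuration with $\omega_s>0$. Join two distinct indices $i,j$ if $\max\{|A_{ij}|,|A_{ji}|\}>1/T$. Let $F_0$ be a spanning forest of this graph, with each edge $(i,j)$ ordered so that $|A_{ij}|>1/T$. Call the components with at least two vertices \textsl{blocks}. Divide the isolated vertices into the set $I_1$ of those $j$ with $x_j\parallel y_j$, and the set $I_2$ of the others.

For $j\in I_2$, the estimate \eqref{eq:angle} provides $i\ne j$ with
\[
\frac s{\max\{s,|A_{ij}|\}}\ll\min\{1,sT^2\}.
\]
Add these edges to the graph and extend $F_0$ to a spanning forest $F$ of the result. No vertex of $I_2$ is isolated in $F$, so $F$ has at least $|I_2|/2$ new edges. Lemma \ref{lem:forest} gives
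\begin{equation}\label{eq:weight}
s^{-2k}\omega_s\lesssim s^{-\#\{\text{blocks}\}}\,s^{-|I_1|}\,\big(Ts^{-1/2}\big)^{|I_2|}\prod_{(i,j)\in F_0}|A_{ij}|^{-1}.
\end{equation}

There are $O(1)$ possibilities for $(F_0,I_1,I_2)$; fix one of them. Fix also $\mathbf x$, and sum over $\mathbf y$. The $j$-th columns of $A$ and $Z$ depend only on $y_j$. Together they are linear coordinates for $y_j$ with bounded distortion, so a cube of side $1/T$ in these coordinates contains $O(1)$ points of $\Lambda$.

Suppose that $j$ lies in a block of size $b$. The column of $Z$, and the entries $A_{ij}$ with $i$ outside the block, are $\lesssim1/T$. Each of the remaining $b$ coordinates contributes $O(T)$ to the sum over $y_j$, or $O(T\log T)$ if it carries a factor $|A_{ij}|^{-1}$ in \eqref{eq:weight}. Hence this sum is $\lesssim T^b$. In the same way, for $j\in I_2$ there are $\lesssim T$ choices of $y_j$. These bounds are uniform in $\mathbf x$. We now sum over $\mathbf x$ and over the $y_j$ with $j\in I_1$, using \eqref{eq:parallel}. The contribution to $\mc E_k(s)$ is
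\[
\lesssim(sT^n)^{-|I_1|}\,\big(T^{2-n}s^{-1/2}\big)^{|I_2|}\prod_{\text{blocks }B}s^{-1}T^{-|B|(n-|B|)} .
\]

Recall that $s\ge T^{\alpha-n}$. Thus each index in $I_1$ contributes at most $T^{-\alpha}$. Each index in $I_2$ contributes at most $T^{(4-n-\alpha)/2}\le T^{-\alpha}$, because $\alpha\le n-4$. Finally, for $2\le b\le k$,
\[
b(n-b)-n\ge(b-1)(n-b-2)\ge(b-1)\alpha ,
\]
so a block of size $b$ contributes at most $T^{-b\alpha}$. The product is at most $T^{-k\alpha}$. \qed

\subsection{Proof in case (a)}

Here we need an arithmetic estimate.

\begin{lem}\label{lem:triples}
Let $N\ge2$, $H\ge0$ and $\delta>0$. The sum of $\|v\times v'\|^{-1}$ over all $v,v',w\in\Z^3$ of norm at most $N$ with $v\times v'\ne0$ and $|\det(v,v',w)|\le H$ is $O_\delta\big(N^{4+\delta}(1+H)\big)$.
\end{lem}

\begin{proof}
Write $v=gu$ and $u\times v'=dz$, where $u,z$ are primitive and $g,d\in\N$. Then $\|v\times v'\|=gd\|z\|\le N^2$ and $u\cdot z=0$. Fix $g,d,u,z$ and the value of the determinant. The vector $v'$ is determined modulo $\Z u$, which leaves $O(N/\|u\|)$ choices. The vector $w$ lies in a fixed coset of the lattice $\Z^3\cap z^\perp$. This lattice has covolume $\|z\|$ and contains the independent vectors $u,v'$ of norm at most $N$. So there are $O(N^2/\|z\|)$ choices of $w$. After summing over $g$ and $d$, the sum in question is
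\begin{equation}\label{eq:uz}
\ll(1+H)N^3(\log N)^2\sum_{\substack{0<\|u\|\le N,\ 0<\|z\|\le N^2\\ u\cdot z=0}}\frac1{\|u\|\,\|z\|^2}.
\end{equation}

The number of orthogonal pairs of non-zero vectors with $\|u\|\le N_1$ and $\|z\|\le N_2$ is $O_\delta((N_1N_2)^{2+\delta})$ for every $\delta>0$. Indeed, if $u_iz_i\ne0$ for some $i$, then the other four coordinates determine this product, and the divisor bound applies. Otherwise $u$ and $z$ have disjoint supports, and there are $O(N_1^2N_2+N_1N_2^2)$ such pairs. By dyadic decomposition the sum in \eqref{eq:uz} is $O_\delta(N^{1+\delta})$ for every $\delta>0$, which proves the lemma.
\end{proof}

Now let $k=2$. By Lemma \ref{lem:forest} with the empty forest and by \eqref{eq:parallel}, the configurations in which both pairs are parallel contribute $\lesssim(sT^n)^{-2}\le T^{-2\alpha}$ to $\mc E_2(s)$.

By symmetry it remains to treat the configurations with $\omega_s>0$ in which $x_1$ and $y_1$ are not parallel. For these, Lemma \ref{lem:forest} and \eqref{eq:angle} give
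\[
s^{-4}\omega_s\lesssim s^{-1}\|x_1\wedge y_1\|^{-1},\qquad\|x_1\wedge y_1\wedge x_2\|\ll s .
\]
Also $y_2$ lies within $O(s)$ of the plane spanned by $x_1$ and $x_2$, which leaves $\lesssim T^2$ choices for it. Select three coordinates on which $x_1$ and $y_1$ remain non-parallel. Apply Lemma \ref{lem:triples} to the restrictions of $Tx_1,Ty_1,Tx_2$ to these coordinates, with $N\ll T$ and $H\ll sT^3$, and count the other $3(n-3)$ entries trivially. The contribution to $\mc E_2(s)$ is
\[
\lesssim T^{-4n}\cdot s^{-1}T^2\cdot T^2\cdot T^{3(n-3)}\cdot T^4(1+sT^3)=s^{-1}T^{-n-1}+T^{2-n}\le T^{-1-\alpha}+T^{2-n}.
\]
Under assumption (a) this is at most $2T^{-2\alpha}$. \qed

\section{Proof of Proposition \ref{prop:count} in Case (c)}\label{sec:many}

In this section $n\ge200$, $k=\lfloor n^2/200\rfloor$ and $\alpha\le1$; in particular $k\ge n$. We sort the configurations according to the set
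\[
J:=\{i: x_i\text{ and }y_i\text{ are not parallel}\},
\]
and estimate the contribution of each $J$ separately.

\subsection{Few non-parallel pairs}

Assume that $|J|\le h$, and choose $J'\supset J$ with $|J'|=h$. For $i\notin J'$ we have $y_i=c_ix_i$, and we put $\gamma_i=\lambda_i-c_i^2\mu_i$. Define $X,Y,P,Z,D_\lambda,D_\mu$ as in Section \ref{sec:few}, using only the indices in $J'$. Then $\|Z\|\ll K^{-2}$, and \eqref{eq:rel} gives
\[
XD_\lambda X^t-YD_\mu Y^t+\sum_{i\notin J'}\gamma_ix_i^2=O(s).
\]
Multiplying on the left by $P$ shows that $\|Z\|\ll\|\gamma\|+s$. Multiplying by $P$ on both sides and using (G2), we then get
\[
\|\gamma\|\ll K\|Z\|^2+s\ll K^{-1}(\|\gamma\|+s)+s .
\]
Since $K$ is large, $\|\gamma\|\ll s$.

Thus for $i\notin J'$ and given $\mu_i$, the number $\lambda_i$ lies in an interval of length $O(s)$. Furthermore, the terms indexed by $J'$ satisfy \eqref{eq:rel} on their own, with $C_1s$ in place of $s$ for some constant $C_1\ge1$. By \eqref{eq:parallel}, the contribution to $\mc E_k(s)$ is
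\[
\lesssim(sT^n)^{-(k-h)}\,\mc E_h(C_1s),
\]
where $\mc E_h$ refers to the balls indexed by $J'$. The pair $(h,\alpha)$ satisfies (b), so this is $\lesssim T^{-k\alpha}$.

\subsection{Many non-parallel pairs}

From now on $|J|>h$. The \textsl{reduction} of a configuration is the tuple formed by all the $x_i$ and by the $y_i$ with $i\in J$. Let $L$ be the span of the squares of these points, and put
\[
\rho:=\dim L,\qquad q:=k+|J|-\rho .
\]
By (G2) and (G1) the matrices $x_1^2,\dots,x_k^2$ are linearly independent, so $q\le|J|\le k$. Fix $J$ and $\rho$, and let $\mc N$ be the number of reductions of configurations with these data and with $\omega_s>0$.

Choose $\rho$ of the squares forming a basis of $L$. They become integer matrices after multiplication by $T^2$, so they span a parallelepiped of volume at least $T^{-2\rho}$. Integrating first over their coefficients, we find that $\omega_s\lesssim(sT^2)^\rho$. Since $\rho\le2k$ and $s\ge T^{-n}$,
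\[
s^{-2k}T^{-2nk}\omega_s\lesssim T^{4k-n\rho}.
\]
Each reduction comes from $O(T^k)$ configurations. As $\alpha\le1$, it therefore suffices to prove that
\begin{equation}\label{eq:goal}
\mc N\lesssim T^{n\rho-6k}.
\end{equation}
When $q$ is small we derive this from the approximate relation \eqref{eq:rel}. When $q$ is large we use the exact relations among the squares instead.

\begin{lem}\label{lem:near}
We have $\mc N\lesssim T^{n(\rho+q)+2k-h(n-h)}$.
\end{lem}

\begin{proof}
Fix $h$ indices in $J$, and let $Y$ be the matrix formed by the corresponding $y_i$. After merging the two terms of each parallel pair, \eqref{eq:rel} becomes an approximate relation among the $\rho+q\le2k$ squares of the reduction, with coefficients $O(K)$. Round the coefficients to multiples of $1/T$; there are $\lesssim T^{2k}$ possible outcomes. Fix one of them, and fix the $\rho+q-h$ points which are not columns of $Y$. The latter can be done in $O(T^{n(\rho+q-h)})$ ways.

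Now $YDY^t$ is determined up to $O(K/T)$, where $D$ is a known diagonal matrix with bounded inverse. Let $Y_0$ be one possible value of $Y$, and let $P_0$ be the projection along its columns. Every other possible value satisfies $P_0YDY^t=O(K/T)$, and hence $P_0Y=O(K/T)$ by (G1). So there are $\lesssim T^h$ choices for each of the $h$ columns of $Y$. Multiplying the three counts proves the lemma.
\end{proof}

\subsection{Exact relations}

We use the standard properties of the dimension of semialgebraic sets \cite{BCR}. In particular, the dimension of such a set is at most the dimension of its image under a projection plus the largest dimension of a fiber. For $z\in\R^n$ write $z\R^n:=\{zu:u\in\R^n\}$, a space of symmetric matrices.

\begin{lem}\label{lem:linalg}
Let $L$ be a linear space of symmetric matrices.
\begin{itemize}
\item[(i)] The set $\{z\in\R^n:z^2\in L\}$ has dimension at most $\sqrt{2\dim L}$.
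\item[(ii)] The set $\{z\ne0: z^2\in L,\ \dim(L\cap z\R^n)\le r\}$ has dimension at most $r$.
\item[(iii)] If $z_1,\dots,z_\ell$ are linearly independent, then
\[
\dim\sum_{i=1}^\ell(L\cap z_i\R^n)\ge\frac12\sum_{i=1}^\ell\dim(L\cap z_i\R^n).
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) If the set has dimension $p$, then its projection to some $p$ coordinates has non-empty interior. The squares of the projected points span all symmetric $p\times p$ matrices. Hence $p(p+1)/2\le\dim L$.

(ii) The set contains a smooth manifold of the same dimension. A tangent vector $u$ to this manifold at $z$ satisfies $zu\in L$, and the map $u\mapsto zu$ is injective.

(iii) Extend $z_1,\dots,z_\ell$ to a basis $z_1,\dots,z_n$, and order the monomials $z_iz_j$ in any way. The dimension of a space of symmetric matrices equals the number of leading monomials of its non-zero elements. All leading monomials of $L\cap z_i\R^n$ contain $z_i$, and a monomial contains at most two of the $z_i$.
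\end{proof}

\begin{lem}\label{lem:support}
Let $2\le2\ell\le n$. Take real points $x_i\in\Omega_i$ for all $i\le k$, and points $y_i\in\Omega_i$ not parallel to $x_i$ for some of the indices $i$. Suppose that the space of linear relations among their squares has dimension $\ell$. Then some relation has non-zero coefficients at points from at least $2\ell$ different balls.
\end{lem}

\begin{proof}
Write the relations as $\sum\lambda_ix_i^2=\sum\mu_iy_i^2$, with $\mu_i=0$ if $y_i$ is absent. Choose a relation $(\lambda^0,\mu^0)$ whose support contains the support of every other relation. Let $S$ be the set of indices which it involves, and suppose that $|S|<2\ell$.

By (G1), the column spaces of the two sides are the spans of $\{x_i:\lambda_i^0\ne0\}$ and $\{y_i:\mu^0_i\ne0\}$. These spans coincide. By (G1) again, the two index sets coincide, so both equal $S$. Thus the matrices with columns $x_i$ and $y_i$, $i\in S$, satisfy $Y=XA$ with $A$ invertible. Condition (G1) forces $A_{jj}\ne0$. Each column of $A$ has another non-zero entry, since $y_j$ is not parallel to $x_j$.

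Every relation satisfies $A_{ij}\mu_j=\lambda_i(A^{-1})_{ji}$, as in \eqref{eq:entries}. Hence $\mu_j/\mu_j^0=\lambda_i/\lambda^0_i$ whenever $A_{ij}\ne0$. So a relation is determined by one number for each component of the graph on $S$ which joins $i$ and $j$ when $A_{ij}\ne0$. Every component has at least two vertices. This gives $\ell\le|S|/2$, a contradiction.
\end{proof}

Put $\ell:=\lfloor n/8\rfloor$. Since $n\ge200$ and $k\le n^2/200$, we have
\begin{equation}\label{eq:constants}
n\ell\ge\frac{n(n-7)}8\ge24k,\qquad n-\ell-2\sqrt k\ge\frac{2n}3 .
\end{equation}

\begin{lem}\label{lem:exact}
Let $\mc Z$ be the set of real tuples $\big((x_i)_{i\le k},(y_i)_{i\in J}\big)$ such that $x_i,y_i\in\Omega_i$, no $y_i$ is parallel to $x_i$, and the span $L$ of the squares has dimension $\rho$. If $q\ge\ell$, then $\dim\mc Z\le n\rho-6k$.
\end{lem}

\begin{proof}
For each tuple in $\mc Z$, extend $x_1^2,\dots,x_k^2$ to a basis of $L$ by adding some of the $y_i^2$. Call the $\rho$ points used \textsl{basic}. The remaining points are the $y_i$ with $i\in J_1$, for some $J_1\subset J$ of size $q$. Put $r_i=\dim(L\cap y_i\R^n)$ for $i\in J_1$. Covering $\mc Z$ by finitely many semialgebraic sets, we may assume that $J_1$ and the numbers $r_i$ are the same for all tuples.

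Let $J_0\subset J_1$ consist of $\ell$ indices with the largest values of $r_i$, and put $r=\min_{i\in J_0}r_i$. Let $\mc Z_0$ be the image of $\mc Z$ under the projection which forgets the $y_i$ with $i\in J_1\setminus J_0$. A point of $\mc Z_0$ determines $L$, and $r_i\le r$ for the forgotten indices. By Lemma \ref{lem:linalg}(ii),
\begin{equation}\label{eq:fiber}
\dim\mc Z\le\dim\mc Z_0+kr .
\end{equation}
We bound $\dim\mc Z_0$ in two ways.

\smallskip
\textit{First bound.} A tuple in $\mc Z_0$ consists of $\rho+\ell\le2k$ points, and the space of relations among their squares has dimension $\ell$. By Lemma \ref{lem:support}, some relation has non-zero coefficients at $2\ell$ points from different balls. These points are linearly independent, so their span is the column space of the sum of their terms in the relation. It is therefore determined by the coefficients and by the other $\rho-\ell$ points. We count parameters for the coefficients, for the other points, and for $2\ell$ points in a known space of dimension $2\ell$. This gives
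\begin{equation}\label{eq:first}
\dim\mc Z_0\le2k+n(\rho-\ell)+4\ell^2\le n\rho+2k-\frac{n\ell}2 .
\end{equation}

\smallskip
\textit{Second bound.} Fix the $\ell$ points $y_i$, $i\in J_0$, which are independent by (G1). Let $P$ be the projection along them. The map $B\mapsto PBP$ vanishes on each of the spaces $y_i\R^n$, $i\in J_0$. So Lemma \ref{lem:linalg}(iii) gives $\dim PLP\le\rho-\ell r/2$. Hence there is a set of at least $\ell r/2$ basic points $z$ whose matrices $(Pz)^2$ lie in the span of the corresponding matrices of the other basic points. This span has dimension at most $2k$. Once the other basic points are fixed, Lemma \ref{lem:linalg}(i) confines each such $Pz$ to a set of dimension at most $2\sqrt k$, and thus $z$ to a set of dimension at most $\ell+2\sqrt k$. By \eqref{eq:constants},
\begin{equation}\label{eq:second}
\dim\mc Z_0\le n(\rho+\ell)-\frac{\ell r}2\big(n-\ell-2\sqrt k\big)\le n\rho+n\ell\Big(1-\frac r3\Big).
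\end{equation}

\smallskip
If $r\le4$, then \eqref{eq:constants}, \eqref{eq:fiber} and \eqref{eq:first} give $\dim\mc Z\le n\rho+2k-12k+4k=n\rho-6k$. If $r\ge5$, then \eqref{eq:constants}, \eqref{eq:fiber} and \eqref{eq:second} give $\dim\mc Z\le n\rho+k(24-7r)\le n\rho-6k$.
\end{proof}

\subsection{Completion of the proof}

Suppose first that $q<\ell$. Since $h(n-h)\ge(n^2-1)/4$ and $8k\le n^2/25$,
\[
nq+2k-h(n-h)\le\frac{n^2}8+2k-\frac{n^2-1}4\le-6k .
\]
So \eqref{eq:goal} follows from Lemma \ref{lem:near}.

Now suppose that $q\ge\ell$. The reductions counted by $\mc N$ lie in the set $\mc Z$ of Lemma \ref{lem:exact}, which does not depend on $T$. They also lie in a product grid with $O(T)$ values in each coordinate. The Zariski closure of $\mc Z$ has the same dimension as $\mc Z$. By slicing with coordinate hyperplanes, a fixed algebraic set of dimension $p$ contains $O(T^p)$ points of such a grid. So \eqref{eq:goal} follows from Lemma \ref{lem:exact}.

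This proves Proposition \ref{prop:count}, and with it Theorems \ref{thm:hole}, \ref{thm:indef} and \ref{thm:def}. \qed

\end{document}
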